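\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2cm]{geometry}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cU}{\mathcal{U}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\nd}{nd}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title{A note on Fano manifolds with no real deformation}
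\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Every Fano manifold of dimension at most three can be deformed to one defined over $\Q$. We show that this fails in higher dimension, even over $\R$: in each dimension $n\geq 8$ there is a Fano manifold of Picard number two that is not deformation equivalent to its complex conjugate. We also construct a Galois-stable deformation family of Fano manifolds with no real member, and we identify the obstruction as a quaternion algebra over $\Q$.
\end{abstract}

\maketitle

\section{Introduction}

This note answers the following question: does every deformation family of Fano manifolds contain a variety defined over the real numbers?

Here a Fano manifold is a smooth connected complex projective variety with ample anticanonical bundle. Two of them are \emph{deformation equivalent}, written $X\sim X'$, if they are joined by a chain of smooth projective families of Fano manifolds over connected bases. The deformation families are thus the connected components of the moduli stack of Fano manifolds. More generally, one can ask over which subfields $k\subset\C$ a given family has a member. A necessary condition is that $X^\sigma\sim X$ for all $\sigma\in\Aut(\C/k)$.

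Whether every deformation class of compact complex manifolds contains a real variety is a basic question of real algebraic geometry. Kharlamov and Kulikov answered it negatively with rigid surfaces of general type \cite{KK1}, and then gave examples in higher dimension \cite{KK2}. Catanese found further examples \cite{Ca}. In a related direction, Serre showed that conjugate varieties need not be homeomorphic \cite{Se64}, and Schreieder found such pairs in every birational class of large dimension \cite{Sc}. These examples rely on fundamental groups, or on blowing up subvarieties with complicated geometry, and they do not provide Fano manifolds.

For Fano manifolds, the results we know of all go the other way. Smooth toric varieties and flag varieties are defined over $\Q$. If a bundle and its base are defined over $\Q$, then the smooth zero loci of its sections deform to zero loci defined over $\Q$. In dimension at most three, the classification provides a model over $\Q$ in every family: see the constructions in \cite{CCGK}, and \cite{ACKM} for finer results over subfields of $\C$. To our knowledge, no family without a member over $\Q$, let alone over $\R$, has appeared in the literature.

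Our main result is the following.

\begin{theorem}\label{thm intro}
For every $n\geq 8$, there is a Fano manifold of dimension $n$ and Picard number $2$ that is not deformation equivalent to its complex conjugate. In particular, no member of its deformation family is defined over $\R$.
\end{theorem}

Theorem \ref{thm main} is more precise: the family has a member over $k$ if and only if $\sqrt{-3}\in k$. The necessary condition above is not sufficient either. Theorem \ref{thm obstruction} gives a Fano manifold that is isomorphic to all its conjugates, and whose family has a member over $k$ exactly when the quaternion algebra $(-1,-3)$ splits over $k$.

The manifolds of Theorem \ref{thm intro} are fibrations in Severi--Brauer surfaces over a projective space. The residue of the Brauer class defines a triple cover of the discriminant with a distinguished automorphism. One eigenvalue of this automorphism is a primitive cube root of unity, and we prove that it is a deformation invariant.

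\begin{remark}
Severi--Brauer schemes of orders go back to Artin \cite{Ar} and Van den Bergh \cite{VdB}. For a symbol algebra of degree $3$ ramified along two crossing divisors, Maeda \cite{Ma} constructed a model with smooth total space; see also Kresch--Tschinkel \cite{KT}. Our local model uses a one-parameter deformation of Maeda's order, and we prove from scratch what we need about it.
\end{remark}

\section{Main result}

We begin with two general facts on deformations. Deformation equivalence of pairs $(Z,A)$, where $A$ is a line bundle on a Fano manifold $Z$, is defined as for manifolds.

In a smooth family of Fano manifolds, the groups $\Pic=H^2(\,\cdot\,,\Z)$ form a local system. By a theorem of Wi\'sniewski \cite{Wi}, the nef cone is locally constant. Hence, if $Z\sim Z'$, there is an isomorphism
\begin{equation}\label{transport}
\varphi:\Pic(Z)\xrightarrow{\ \sim\ }\Pic(Z')
\end{equation}
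that preserves the canonical class, the intersection numbers and the nef cone, and such that $(Z,A)\sim(Z',\varphi(A))$ for all $A$.

\begin{lemma}\label{lem curve}
Two deformation equivalent pairs are fibres of one family of pairs over a smooth irreducible curve.
\end{lemma}

\begin{proof}
Choose $m$ such that $-mK$ is very ample on all members of the finitely many families involved. Let $J$ be the open subscheme of the Hilbert scheme that parametrizes Fano manifolds $Z$ embedded by $|-mK_Z|$. The Euler sequence, Kodaira vanishing and the Nakano vanishing $H^2(Z,T_Z)=0$ show that the normal bundle has no $H^1$, so $J$ is smooth. Since $H^1(Z,\cO)=H^2(Z,\cO)=0$, the relative Picard scheme of the universal family is \'etale over $J$, hence smooth too.

The two pairs give points in one connected component of this Picard scheme, and that component is irreducible. Join them by an irreducible curve and normalize it. The required line bundle exists on the induced family because the Brauer group of a smooth complex curve is trivial.
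\end{proof}

We now construct the local model. Let $\omega$ be a primitive cube root of unity, and set
\[
\Lambda:=\C[x,y,z]\langle u,v\rangle\,/\,\bigl(vu-\omega uv-\kappa,\ u^3-x,\ v^3-y\bigr),\qquad \kappa:=(1-\omega)z .
\]
The elements $u^3$ and $v^3$ are already central modulo the first relation, so $\Lambda$ is free over $\C[x,y,z]$ with basis $u^iv^j$, $0\leq i,j\leq 2$. Let $W$ be the scheme of rank $3$ quotients of the left module $\Lambda$ on which $u,u^2,v,v^2$ have trace zero. It is closed in a Grassmann bundle over $\A^3$, so the projection $p:W\to\A^3$ is projective.

By the Cayley--Hamilton theorem, a point of $W$ is a $3$-dimensional space with two endomorphisms $U,V$ and a vector $w$ generating it under $U,V$, such that
\begin{equation}\label{relations}
VU-\omega UV=\kappa\cdot\mathrm{id},\qquad \tr U=\tr U^2=\tr V=\tr V^2=0 .
\end{equation}
Then $x=\det U$ and $y=\det V$. Let $W_1$, $W_2$, $W_3$ be the open subsets of $W$ where, respectively,
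\[
(w,Uw,U^2w),\qquad (w,Vw,V^2w),\qquad (w,Uw,Vw)
\]
is a basis. Put $\delta:=xy-z^3$.

\begin{lemma}\label{lem local}
\leavevmode
\begin{enumerate}
\item The $W_i$ cover $W$, and $W$ is a smooth irreducible variety of dimension $5$.
\item Over $\{x\delta\neq0\}$, the algebra $\Lambda$ is the symbol algebra of degree $3$ with entries $x$ and $\delta/x$, and $W$ is its Severi--Brauer scheme.
\item Over a point with $x\neq0$ and $\delta=0$, the fibre of $p$ has three irreducible components, indexed by the cube roots of $x$.
\item All fibres of $p$ are connected of dimension $2$.
\end{enumerate}
Statements (2) and (3) also hold with $y$ in place of $x$.
\end{lemma}

\begin{proof}
The definitions are symmetric under $(U,V,x,y,\omega)\mapsto(V,U,y,x,\omega^{-1})$. This gives the last sentence and reduces $W_2$ to $W_1$.

(1) At a point outside $W_3$, the vectors $w,Uw,Vw$ span a plane. By symmetry we may assume that it is spanned by $w$ and $Uw$. If it contained $U^2w$, it would be stable under $U$, and also under $V$ by \eqref{relations}. This is impossible, so the point lies in $W_1$.

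On $W_1$, the commutation relation determines $V$ from $Vw$, and we get
\[
U=\begin{pmatrix}0&0&x\\1&0&0\\0&1&0\end{pmatrix},\qquad
V=\begin{pmatrix}p_0&\omega xp_2+\kappa&\omega^2xp_1\\ p_1&\omega p_0&\omega^2(xp_2-\kappa)\\ p_2&\omega p_1&\omega^2p_0\end{pmatrix}.
\]
These matrices satisfy \eqref{relations} identically. So $W_1\cong\A^5$, with coordinates $x,z,p_0,p_1,p_2$.

On $W_3$, the first columns of $U$ and $V$ are prescribed. The conditions $\tr U=\tr V=0$ and the commutation relation applied to $w$ express the two lower right $2\times2$ blocks in terms of four entries $a,b,c,d$. The first rows are then determined by $\tr U^2=\tr V^2=0$ and by the $(1,1)$ and $(3,3)$ entries of the commutation relation. With $e:=ad+\omega bc$, the result is
\[
U=\begin{pmatrix}0&-b^2-ac&\omega e+\kappa\\1&b&c\\0&a&-b\end{pmatrix},\qquad
V=\begin{pmatrix}0&\omega^2(e-\kappa)&\omega bd-\omega^2c^2\\0&\omega c&d\\1&-\omega b&-\omega c\end{pmatrix}.
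\]
Multiplying out, and using $1+\omega+\omega^2=0$, one checks that \eqref{relations} holds identically. So $W_3\cong\A^5$, with coordinates $a,b,c,d,z$. Finally, $W_3\cap W_1=\{a\neq0\}$ and $W_3\cap W_2=\{d\neq0\}$ are non-empty, so $W$ is irreducible.

(2) When $x$ is invertible, so is $u$. Put $v':=v-zu^{-1}$. Then $v'u=\omega uv'$. The cube of a sum of two $\omega$-commuting elements is the sum of their cubes, so $v'^3=y-z^3/x=\delta/x$. This is the presentation of the symbol algebra. The reduced traces of $u,u^2,v,v^2$ vanish, so the trace conditions hold on the whole Severi--Brauer scheme.

(3) The eigenvalues of $U$ are the three cube roots of $x$. In an eigenbasis, $V':=V-zU^{-1}$ is a cyclic shift with coefficients $q_0,q_1,q_2$ whose product is $\delta/x=0$. For any such $V'$, the trace conditions hold. The fibre is therefore the quotient, by the diagonal torus, of a dense open subset of $\{q_0q_1q_2=0\}\times\C^3$, where the last factor records $w$. It has three components, distinguished by the eigenvalue of $U$ on the line that $V'$ kills.

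(4) The fibres are connected by (1), (2) and Zariski's main theorem, and they have dimension at least $2$. The action $(U,V)\mapsto(\lambda U,\lambda^2V)$ of $\C^*$ contracts $\A^3$ to the origin. By semicontinuity, it suffices to bound the dimension of $p^{-1}(0)$. On $W_1\cap\{x=z=0\}$ we have $y=p_0^3$, so $p^{-1}(0)\cap W_1$ has dimension $2$, and the same holds for $W_2$. Outside $W_1\cup W_2$ we have $a=d=0$, and then $x=-b^3$ and $y=c^3$. This adds a single point to $p^{-1}(0)$.
\end{proof}

We next globalize $W$. Let $N\geq6$, let $S$ be the homogeneous coordinate ring of $\PP^N$, and let $f,g,h\in S$ be forms of degrees $3,6,3$. Give $u$ and $v$ the degrees $1$ and $2$. Substituting $(f,g,h)$ for $(x,y,z)$ turns $\Lambda$ into a sheaf of algebras
\[
\mathcal{A}=\bigoplus_{0\leq i,j\leq2}\cO_{\PP^N}(-i-2j)\,u^iv^j .
\]
Let $\pi:X\to\PP^N$ be the scheme of rank $3$ quotient modules of $\mathcal A$ satisfying the trace conditions. Locally on $\PP^N$ it is a base change of $p$. Let $\xi$ be the determinant of the universal quotient, and put $H:=\pi^*\cO(1)$ and $L:=\xi+6H$. We also consider
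\[
D:=\{fg=h^3\}\subset\PP^N,\qquad \widetilde D:=\{r^3=f,\ s^3=g,\ rs=h\},
\]
where $\widetilde D$ lies in the total space of $\cO(1)\oplus\cO(2)$, with fibre coordinates $r,s$.

The evaluation map $(f,g,h,P)\mapsto(f(P),g(P),h(P))\in\A^3$, for $P\in\A^{N+1}\smallsetminus\{0\}$, is smooth. Pull back along it the smooth varieties $W\to\A^3$ and $\A^2\to\A^3$, $(r,s)\mapsto(r^3,s^3,rs)$. Generic smoothness shows that, for general $(f,g,h)$, the schemes $X$ and $\widetilde D$ are smooth of dimensions $N+2$ and $N-1$, and $f,g$ are coprime. We fix such forms with rational coefficients. Then $X$ is defined over $\Q(\omega)$, and for $\sigma\in\Aut(\C)$ the conjugate $X^\sigma$ is given by the same construction with $\sigma(\omega)$ in place of $\omega$.

The ring $\widetilde S:=S[r,s]/(r^3-f,s^3-g,rs-h)$ is a complete intersection of dimension $N\geq3$, finite over $S$. Hence $H^0(\widetilde D,\cO(m))=\widetilde S_m$ and $H^1(\widetilde D,\cO(m))=0$ for all $m$. In particular $\widetilde D$ is connected, and
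\begin{equation}\label{sections}
H^0(\widetilde D,\cO(1))=S_1\oplus\C r,\qquad H^1(\widetilde D,\cO(1))=0 .
\end{equation}
The group $\mu_3$ acts on $\widetilde S$ by $(r,s)\mapsto(\zeta r,\zeta^{-1}s)$, with ring of invariants $S/(fg-h^3)$. So $D=\widetilde D/\mu_3$ is an integral normal hypersurface of degree $9$ with quotient singularities. The function field of $\widetilde D$ is the cubic extension of $\C(D)$ obtained by adjoining a cube root of (a dehomogenization of) $f$.

\begin{proposition}\label{prop fano}
The variety $X$ is a Fano manifold of Picard number $2$, with
\[
-K_X=L+(N-5)H .
\]
Its nef cone is spanned by $H$ and $L$. The class $L$ is big and $H$ is not.
\end{proposition}

\begin{proof}
By Lemma \ref{lem local}, the fibres of $\pi$ are connected of dimension $2$, so $X$ is connected. They are projective planes outside $D\cup\{f=g=0\}$. The three components of a general fibre over $D$ are permuted transitively, because $\widetilde D$ is irreducible. Hence the preimage of every prime divisor of $\PP^N$ is irreducible, and $X$ has Picard number $2$.

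On a general fibre the universal quotient is $\cO(1)^{3}$, so $-K_X-\xi$ is a rational multiple of $H$. We compute this multiple on the open set $X_1\subset X$ corresponding to $W_1$. There the universal quotient is $\cO\oplus\cO(-1)\oplus\cO(-2)$, so $\xi=-3H$. The coordinates $p_0,p_1,p_2$ have degrees $2,1,0$, and $X_1$ is the hypersurface $\{\det V=g\}$, of class $6H$, in the total space of $\cO(2)\oplus\cO(1)\oplus\cO$. By adjunction,
\[
-K_{X_1}=(N+1)H+3H-6H=(N+1)H+\xi .
\]
The locus $p_0=p_1=p_2=0$ of $X_1$ is a copy of the positive-dimensional projective set $\Sigma:=\{f=g=h=0\}$, on which $H$ is ample. Therefore $-K_X=(N+1)H+\xi=L+(N-5)H$.

The determinants $w\wedge Uw\wedge U^2w$ and $w\wedge Uw\wedge Vw$ are sections of $\xi+3H$, and $w\wedge Vw\wedge V^2w$ is a section of $L$. They have no common zero by Lemma \ref{lem local}(1), so $L$ is globally generated. It is also $\pi$-ample, since $\xi$ is the Pl\"ucker bundle. Hence $L+mH$ is ample for $m\geq1$, and $X$ is Fano.

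The bundle $L$ is trivial on the open set corresponding to $W_2$, which also contains a copy of $\Sigma$. So $L$ is nef but not ample, and the same is true of $H$. Thus they span the nef cone. Finally, $H$ is not big, while $L=(\xi+3H)+3H$ is a positive combination of two independent effective classes, hence is big.
\end{proof}

We now define the invariant. Call a pair $(Z,A)$ \emph{admissible} if the following two conditions hold.
\begin{itemize}
\item The system $|A|$ defines a morphism $Z\to\PP^N$ whose generic fibre is a Severi--Brauer surface.
\item The class of this surface, under $H^1(\C(\PP^N),\PGL_3)\to H^2(\C(\PP^N),\mu_3)$, has non-zero residue along exactly one prime divisor $\Delta$.
\end{itemize}
The residue lies in $H^1(\C(\Delta),\Z/3)$. It therefore defines a cyclic cubic extension of $\C(\Delta)$ \emph{together with a generator} $\gamma$ of its Galois group. Let $\widetilde\Delta$ be the normalization of $\Delta$ in this extension, and put
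\[
\tau(Z,A):=\det\bigl(\gamma\mid H^0(\widetilde\Delta,\cO(1))\bigr)\in\mu_3(\C).
\]
No root of unity is chosen in this definition. Hence
\begin{equation}\label{equivariance}
\tau(Z^\sigma,A^\sigma)=\sigma\bigl(\tau(Z,A)\bigr)\qquad\text{for all }\sigma\in\Aut(\C).
\end{equation}

\begin{lemma}\label{lem tau}
The pair $(X,H)$ is admissible, and $\tau(X,H)$ is a primitive cube root of unity.
\end{lemma}

\begin{proof}
Since $\pi_*\cO_X=\cO$, the morphism $\pi$ is given by $|H|$. By Lemma \ref{lem local}(2), the class of its generic fibre is unramified outside $D$, and its residue along $D$ defines the extension by a cube root of $f$. So $\Delta=D$ and $\widetilde\Delta=\widetilde D$, and $\gamma$ is a non-trivial element of $\mu_3$. By \eqref{sections}, $\tau(X,H)$ is the eigenvalue of $\gamma$ on $r$.
\end{proof}

The next proposition is the main step. We use the following standard facts on residues \cite[Chapters 1--3]{CTS}. On a smooth variety, a Brauer class of the function field extends to the complement of its ramification divisor. Its residue extends to a torsor over the smooth locus of that divisor, compatibly with restriction to transversal subvarieties. Pulling back multiplies residues by ramification indices.

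\begin{proposition}\label{prop deform}
Let $\cX\to T$ be a smooth family of Fano manifolds over a smooth irreducible curve, and let $\cH$ be a line bundle on $\cX$. Assume that $(\cX_0,\cH_0)\cong(X,H)$ for some $0\in T$. Then, for all but finitely many $t\in T$, the pair $(\cX_t,\cH_t)$ is admissible and $\tau(\cX_t,\cH_t)=\tau(X,H)$.
\end{proposition}

\begin{proof}
We may shrink $T$ around $0$, and replace it by a finite cover.

\emph{Step 1: the ramification divisor.} By Kodaira vanishing, $H^i(X,H)=0$ for $i>0$. After shrinking $T$, the morphism $\pi$ therefore extends to $\Pi:\cX\to\PP^N\times T$, given on each $\cX_t$ by $|\cH_t|$. We may assume that all fibres of $\Pi$ have dimension $2$, so that $\Pi$ is flat. Since $\PP^2$ is rigid, $\Pi$ is a Severi--Brauer scheme over an open set $\cU$, which we may assume meets every $\PP^N\times\{t\}$. Let $\alpha\in\Br(\cU)$ be its class, and let $\alpha_t$ be the restriction of $\alpha$ to $\cU_t$.

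Let $\cD\subset\PP^N\times T$ be the reduced ramification divisor of $\alpha$. It is disjoint from $\cU$, hence flat over $T$. After a finite base change, we may assume that the components of $\cD$, and the cubic covers defined by the residues along them, have geometrically irreducible generic fibres over $T$. Then, for general $t$, the divisor $\cD_t$ is reduced and is exactly the ramification divisor of $\alpha_t$. Moreover $\alpha_0$ is unramified outside $\cD_0$, so $D\subset\cD_0$.

\emph{Step 2: $\cD_0=D$ as divisors.} Since $\deg\cD_t$ is constant, it suffices to prove that $\deg\cD_t\leq9$ for general $t$.

Consider the pairs $(\ell,t)$, where $\ell\subset\PP^N$ is a line, such that $\ell\times\{t\}$ meets $\cU$ and the threefold $\cX_{\ell,t}:=\Pi^{-1}(\ell\times\{t\})$ is smooth. They form an irreducible variety, so $b_2(\cX_{\ell,t})$ is constant. By Tsen's theorem, the generic fibre of $\cX_{\ell,t}\to\ell$ is a projective plane. Hence $\cX_{\ell,t}$ is rational, and
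\begin{equation}\label{betti}
b_2(\cX_{\ell,t})=2+\sum_{P\in\ell}(m_P-1),
\end{equation}
where $m_P$ is the number of irreducible components of the fibre over $P$. For $t=0$ and $\ell$ general, Lemma \ref{lem local} gives $b_2=2+9\cdot2=20$.

Now let $t$ be general and let $\Delta$ be a component of $\cD_t$. For a general line $\ell$, the morphism $\cX_{\ell,t}\to\ell$ has a section. As $\cX_{\ell,t}$ is smooth, this section meets every fibre at a smooth point of that fibre. So the divisor $\Pi_t^*\Delta$ has a component $E$ of multiplicity one.

The class $\alpha_t$ vanishes in the function field of $\cX_t$. Taking the residue along $E$, we see that the residue of $\alpha_t$ along $\Delta$ vanishes in $\C(E)$. Thus $\C(E)$ contains a cubic extension of $\C(\Delta)$, and the general fibre of $E\to\Delta$ has at least three components. For general $\ell$, formula \eqref{betti} now gives $20\geq2+2\deg\cD_t$, as required.

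\emph{Step 3: the covers form a flat family.} By Step 2, $\cD_0=D$ is normal with quotient singularities, which are rational. After shrinking $T$, all the $\cD_t$ are normal, and $\cD$ is irreducible with rational singularities, because these properties of a fibre propagate in flat families \cite{El}. Being a hypersurface in a smooth variety, $\cD$ is Gorenstein, hence canonical \cite[Corollary 5.24]{KM}.

Let $\widetilde\cD$ be the normalization of $\cD$ in the cubic extension defined by the residue of $\alpha$, with its distinguished automorphism $\gamma$. The finite morphism $\widetilde\cD\to\cD$ is \'etale over the smooth locus of $\cD$. A finite normal cover of a klt variety that is \'etale in codimension one is klt, and klt varieties are Cohen--Macaulay \cite[Proposition 5.20 and Theorem 5.22]{KM}. So every fibre $\widetilde\cD_t$ is Cohen--Macaulay. It is also \'etale over the smooth locus of $\cD_t$, hence smooth in codimension one, hence normal.

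It follows that, for $t=0$ and for general $t$, the pair $(\cX_t,\cH_t)$ is admissible and $(\widetilde\cD_t,\gamma)$ is the cover attached to it. In particular $\widetilde\cD_0=\widetilde D$. By the vanishing in \eqref{sections}, the spaces $H^0(\widetilde\cD_t,\cO(1))$ are the fibres of a vector bundle near $t=0$. The automorphism $\gamma$ acts on this bundle, and its determinant is a cube root of unity, hence constant.
\end{proof}

Taking $N=n-2$ and $k=\R$ in the following statement gives Theorem \ref{thm intro}.

\begin{theorem}\label{thm main}
For $\sigma\in\Aut(\C)$, we have $X^\sigma\sim X$ if and only if $\sigma(\omega)=\omega$. The deformation family of $X$ has a member defined over a subfield $k\subset\C$ if and only if $\omega\in k$.
\end{theorem}

\begin{proof}
Both ``if'' statements hold because $X$ is defined over $\Q(\omega)$.

Assume that $X\sim X^\sigma$, and let $\varphi$ be as in \eqref{transport}. By Proposition \ref{prop fano}, the nef cone has exactly one extremal ray with zero top self-intersection. So $\varphi(H)$ and $\varphi(L)$ are multiples of $H^\sigma$ and $L^\sigma$ respectively. Since $\varphi$ preserves $-K=L+(N-5)H$, we get $\varphi(H)=H^\sigma$.

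By Lemma \ref{lem curve}, the pairs $(X,H)$ and $(X^\sigma,H^\sigma)$ are fibres of one family over a smooth irreducible curve. Proposition \ref{prop deform} applies at both points, since $X^\sigma$ comes from the same construction. Together with \eqref{equivariance}, this gives
\[
\tau(X,H)=\tau(X^\sigma,H^\sigma)=\sigma\bigl(\tau(X,H)\bigr).
\]
By Lemma \ref{lem tau}, $\sigma$ fixes $\omega$.

Finally, if a member of the family is defined over $k$, then $X^\sigma\sim X$ for every $\sigma\in\Aut(\C/k)$. All these $\sigma$ fix $\omega$, so $\omega\in k$.
\end{proof}

\section{Obstruction for a Galois-stable family to have a rational member}

We now use Theorem \ref{thm main} to build a family that is stable under $\Aut(\C)$ and still has no real member. As in the curves of Earle \cite{Ea} and Shimura \cite{Sh}, the reason is a conjugation symmetry of order four that cannot be replaced by an involution.

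Take $N=9$, so that $\dim X=11$ and $-K_X=L+4H$. For $i\in\Z/4$, let $Y_i$ be $X$ if $i$ is even, and the complex conjugate of $X$ if $i$ is odd. Let $H_i$ and $L_i$ be the pull-backs to $Y:=Y_0\times Y_1\times Y_2\times Y_3$ of the classes $H$ and $L$ of the $i$-th factor. Put
\[
M_i:=H_i+2H_{i+1},\qquad Z:=\PP\Bigl(\bigoplus_{i\in\Z/4}\cO_Y(M_i)\Bigr),
\]
where $\PP$ denotes the bundle of rank one quotients. Let $\eta$ be the tautological class, which is globally generated and relatively ample. Then
\begin{equation}\label{canonical}
-K_Z=4\eta+\sum_i(L_i+H_i).
\end{equation}
Since $\sum_i(L_i+H_i)$ is ample on $Y$, the variety $Z$ is a Fano manifold, of dimension $47$.

The variety $Z$ is defined over $\Q(\omega)$. Conjugation maps $Y_i$ to $Y_{i+1}$ and $M_i$ to $M_{i+1}$. It therefore induces an automorphism $\psi$ of the $\Q(\omega)$-model of $Z$ that is semilinear for $\omega\mapsto\omega^{-1}$ and satisfies $\psi^4=1$. In particular, $Z$ is isomorphic to all its conjugates.

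\begin{lemma}\label{lem rotation}
Let $\theta$ be an automorphism of $\Pic(Z)$ that preserves the canonical class, the intersection numbers and the nef cone. Then there is $j\in\Z/4$ such that $\theta(H_i)=H_{i+j}$ and $\theta(L_i)=L_{i+j}$ for all $i$.
\end{lemma}

\begin{proof}
The nef classes $\eta$, $H_i$, $L_i$ form a basis of $\Pic(Z)\otimes\Q$. If $m\eta+A$ is nef, with $A$ pulled back from $Y$, then $m\geq0$. Restricting to the four sections of $Z\to Y$ given by the summands shows that every $mM_j+A$ is nef. For each $i$, some $M_j$ does not involve the factor $Y_i$, so $A$ is nef. Hence this basis spans the nef cone, and by \eqref{canonical} the automorphism $\theta$ permutes it.

Write $\nd$ for the numerical dimension of a nef class. We have $\nd(H_i)=9$, $\nd(L_i)=11$ and $\nd(\eta)\geq\nd(M_0)=18$. Moreover $\nd(H_i+L_j)=11$ only if $i=j$. So $\theta$ fixes $\eta$, and it acts on the $H_i$ and on the $L_i$ by the same permutation of $\Z/4$.

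The push-forward of $\eta^{3+m}$ to $Y$ is the complete symmetric polynomial of degree $m$ in the $M_i$. View it as a polynomial in $H_0,\dots,H_3$. On $Y_i$ we have $H_i^{10}=0$ and $H_i^9L_i^2=9$. So, for $m\leq3$, the coefficient of $\prod H_i^{m_i}$ in this polynomial is
\[
9^{-4}\ \eta^{3+m}\cdot\prod_iL_i^2H_i^{9-m_i}.
\]
Hence the permutation preserves these polynomials. By Newton's identities, it preserves $\sum_iM_i^3$. In this last polynomial the coefficient of $H_i^2H_j$ is $6$ exactly when $j=i+1$. So the permutation commutes with $i\mapsto i+1$, and it is a translation.
\end{proof}

\begin{lemma}\label{lem contraction}
For $i=1,2$, let $Z_i\to B_i$ be a surjective morphism of Fano manifolds with connected fibres, and let $A_i$ be the pull-back of an ample line bundle. If $(Z_1,A_1)\sim(Z_2,A_2)$, then $B_1\sim B_2$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem curve}, both pairs are fibres of a family $(\mathcal Z,\mathcal L)$ over a smooth irreducible curve $T$. Let $q:\mathcal Z\to T$ be the projection. By \cite{Wi}, $\mathcal L$ is nef on every fibre. The relative base-point-free theorem \cite[Theorem 3.24]{KM} shows that $\bigoplus_{m\geq0}q_*\mathcal L^{\otimes m}$ is finitely generated. By Kodaira vanishing, its graded pieces are locally free and commute with base change. So its $\Proj$ is a flat projective family over $T$ having $B_1$ and $B_2$ as fibres. The locus where the fibre is a Fano manifold is open in $T$, hence connected.
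\end{proof}

We can now determine the fields over which the family of $Z$ has a member.

\begin{theorem}\label{thm obstruction}
The Fano manifold $Z$ is isomorphic to all its conjugates. Its deformation family has a member defined over a subfield $k\subset\C$ if and only if the quaternion algebra $(-1,-3)$ is trivial in $\Br(k)$. In particular, the family has no real member.
\end{theorem}

\begin{proof}
If $\omega\in k$, then $Z$ is defined over $k$ and the algebra splits. Assume that $\omega\notin k$. By \cite[Theorem 1.2.4]{Se92}, the algebra $(-1,-3)$ splits over $k$ if and only if $k(\omega)=k(\sqrt{-3})$ is contained in a cyclic extension of $k$ of degree $4$.

Suppose that $k'$ is such an extension, and let $\gamma$ generate its Galois group. Since $\gamma(\omega)=\omega^{-1}$ and $\psi^4=1$, the automorphism $\psi\otimes\gamma$ of $Z_{k'}$ is a Galois descent datum. As $Z$ is projective, it descends to $k$.

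Conversely, let $Z'$ be a variety over $k$ with $Z'_\C\sim Z$. Choose $\varphi:\Pic(Z)\to\Pic(Z'_\C)$ as in \eqref{transport}, and put $A_i:=L_i+H_i$, the pull-back of an ample class on $Y_i$. The group $\Aut(\C/k)$ acts on $\Pic(Z'_\C)$ through the Galois group of a finite extension of $k$. It preserves the canonical class, the intersection numbers and the nef cone. By Lemma \ref{lem rotation}, there is a homomorphism $j:\Aut(\C/k)\to\Z/4$, factoring through this Galois group, such that $\varphi(A_i)^\sigma=\varphi(A_{i+j(\sigma)})$. Therefore
\[
(Z^\sigma,A_0^\sigma)\sim\bigl(Z'_\C,\varphi(A_0)^\sigma\bigr)=\bigl(Z'_\C,\varphi(A_{j(\sigma)})\bigr)\sim(Z,A_{j(\sigma)}).
\]
Lemma \ref{lem contraction} gives $X^\sigma\sim Y_{j(\sigma)}$. By Theorem \ref{thm main}, $j(\sigma)$ is even if and only if $\sigma$ fixes $\omega$. Since $\omega\notin k$, the homomorphism $j$ is onto. It defines a cyclic extension of $k$ of degree $4$ containing $k(\omega)$, so the algebra splits.
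\end{proof}

\begin{remark}
The family of $Z$ has members over $\Q(\sqrt{-1})$ and over $\Q(\sqrt{-3})$, but not over their intersection. We do not know whether a family with no real member exists in dimensions $4$ to $7$, or with Picard number one.
\end{remark}

\end{document}
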